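\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\numberwithin{equation}{section}

\begin{document}

\title{On inelastic collisions and soliton resolution for generic gKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalized Korteweg--de Vries equation (gKdV) with a smooth nonlinearity which is generic in the sense of Baire. We show that a solution which travels to the right without emitting or absorbing radiation is a single soliton, whatever its size. In particular, every collision of solitons is inelastic. For generic nonlinearities in an open set near the quartic one, we deduce that every $H^1$ solution resolves into solitons in the regions $x>\beta t$, $\beta>0$. The proof combines nonlinear profiles, defined as weak limits, with a Fermi Golden Rule at high frequency.
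\end{abstract}

\section{Introduction}

The \textit{Soliton Resolution Conjecture} predicts that a solution of a dispersive equation eventually splits into solitons and radiation. It goes back to the experiments of Zabusky--Kruskal \cite{ZK} on the equation
\begin{equation}\label{gkdv}
u_t+(u_{xx}+f(u))_x=0,\qquad (t,x)\in\R^2,
\end{equation}
with $f(u)=u^2$. For this $f$, the emergence of solitons from smooth decaying data was proved by inverse scattering, see Eckhaus--Schuur \cite{ES}. Komech and Kopylova \cite{KK} conjecture soliton asymptotics for \textit{generic} translation invariant Hamiltonian equations. For nonintegrable $f$, two groups of results on \eqref{gkdv} are relevant here.

The first concerns solutions close to one soliton, or to a sum of well separated solitons \cite{PW,MM01,MMT,MM08}. Its cornerstone in $H^1$ is the \textit{Liouville theorem} of Martel--Merle: a solution which stays close to a soliton and does not disperse is a soliton. Friederich \cite{Fr} has a version near sums of solitons. Far from solitons, $L^2$--compact solutions moving to the right are smooth and decay exponentially, see Laurent--Martel \cite{LM}. To our knowledge they have not been classified for any nonintegrable equation with solitons.

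The second concerns collisions. There are solutions which converge to a prescribed sum of solitons as $t\to-\infty$, see \cite{Ma}. Outside the integrable cases, they are expected to produce radiation. For $f(u)=u^4$, Martel--Merle proved this for two solitons with very different or nearly equal speeds \cite{MM11a,MM11b}, and later under explicit restrictions on the speeds \cite{MM15}. Mu\~noz \cite{Mu} treated general $f$ and two small solitons of very different sizes. We know of no result for arbitrary speeds and an arbitrary number of solitons.

A related strategy appears in Cuccagna--Maeda \cite{CM}, who study an NLS--ODE model. Following Nakanishi \cite{Na}, they define the nonlinear profiles of a large solution as weak limits of its translates. They then use \textit{radiation damping}, in the form of the Fermi Golden Rule of \cite{Si,SW}, to remove the oscillations which virial inequalities do not control. We also combine weak limits with radiation damping. The estimates have to be different, since our oscillations are not small and are not described by an ODE.

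Set $F(s)=\int_0^sf$. The conserved mass and energy are
\[
\bP(u)=\frac12\int u^2dx,\qquad \bE(u)=\int\Big(\frac12u_x^2-F(u)\Big)dx .
\]
A \textit{soliton} is a solution $Q(x-ct)$ with $0\ne Q\in H^1(\R)$ and $c>0$. Fix an integer $m\ge2$ and any $f_*\in C^\infty(\R,\R)$ with $f_*(0)=f_*'(0)=0$. Our space of nonlinearities is
\[
\cF=\{f_*+g:\ g\in\mathcal S(\R,\R),\ g(s)=O(s^m)\text{ as }s\to0\},
\]
with the topology of the Schwartz class $\mathcal S$. It is completely metrizable, so its residual subsets are dense.

\begin{definition}\label{def:nd}
A solution $u$ of \eqref{gkdv} is \textit{non dispersive} if it is defined and bounded in $H^1$ for $t\in\R$ and if, for some $\beta>0$,
\begin{equation}\label{nd}
\lim_{t\to+\infty}\int_{x<\beta t}u^2dx=0,\qquad \lim_{t\to-\infty}\int_{x>\beta t}u^2dx=0 .
\end{equation}
\end{definition}

Our first result is a Liouville theorem with no closeness or smallness hypothesis.

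\begin{theorem}\label{thm:A}
There is a residual set $\cG\subset\cF$ such that, for $f\in\cG$, every nonzero non dispersive solution of \eqref{gkdv} is a soliton.
\end{theorem}

The following consequences are immediate from Definition \ref{def:nd}.

\begin{corollary}
Let $f\in\cG$ and let $u$ be a solution bounded in $H^1$ for $t\in\R$.
\begin{enumerate}
\item Suppose that $u(t)-\sum_{j=1}^NQ_j(\cdot-x_j(t))\to0$ in $H^1$ as $t\to-\infty$. Here $N\ge2$, the $Q_j$ are soliton profiles, $x_j(t)/t\to c_j>0$, and $|x_i-x_j|\to\infty$ for $i\ne j$. Then $\limsup_{t\to+\infty}\int_{x<\beta t}u^2dx>0$ for every $\beta>0$. In particular, $u$ is not asymptotic to a finite sum of solitons as $t\to+\infty$.
\item Suppose that $\{u(t,\cdot+X(t))\}_{t\in\R}$ is relatively compact in $L^2$, where $\liminf_{|t|\to\infty}X(t)/t>0$. Then $u$ is zero or a soliton.
\end{enumerate}
\end{corollary}

For the second result we assume that, for a small absolute constant $\varepsilon_0$,
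\begin{equation}\label{H}
F(s)=s^5\Phi(s),\quad \Phi'\ge0,\quad |\Phi-\tfrac15|+|s\Phi'|+|s^2\Phi''|\le\varepsilon_0\ \text{ on }\R .
\end{equation}
Then all $H^1$ solutions are global and bounded in $H^1$, by the Gagliardo--Nirenberg inequality. For each $c>0$ there is exactly one even soliton profile $Q_c$.

\begin{theorem}\label{thm:B}
Let $f\in\cG$ satisfy \eqref{H} and let $u(0)\in H^1(\R)$ be arbitrary. Then there is a family of speeds $c_j>0$, which may be empty, finite or a sequence tending to $0$, and there are functions $x_j(t)$, with the following properties. As $t\to+\infty$ we have $x_j(t)/t\to c_j$ and $|x_i(t)-x_j(t)|\to\infty$ for $i\neq j$. For every $\beta>0$ different from all the $c_j$,
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{c_j>\beta}Q_{c_j}(\cdot-x_j(t))\Big\|_{H^1(x>\beta t)}=0 .
\]
\end{theorem}

Convergence holds for all times, not only along a sequence. To our knowledge, this is the first soliton resolution theorem for arbitrary data for a nonintegrable equation of KdV type.

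\begin{remark}
Take $m=4$ and let $f_*$ be the derivative of $s^5(\frac15+\varepsilon\arctan s)$, with $\varepsilon>0$ as small as we like. Then \eqref{H} holds on a whole neighborhood of $f_*$ in $\cF$.
\end{remark}

\begin{remark}
Some restriction on $f$ is necessary in Theorem \ref{thm:A}, because the multi--solitons of KdV and mKdV are non dispersive. Our method does not decide whether the conclusions hold for a given $f$, such as $u^4$. Like the $H^1$ stability results quoted above, Theorem \ref{thm:B} does not describe the region $x\le o(t)$, which contains the radiation.
\end{remark}

The proof has three ingredients. The first is radiation damping. A local extremum of $u(t,\cdot)$ whose height changes in time turns the fine structure of $f$ into high harmonics. Their Fourier transform does not vanish on the dispersion curve $\tau=\xi^3$, so they radiate. We deduce that for generic $f$ the extrema of an exponentially localized solution have constant height. Perturbations of the nonlinearity were used to destroy Klein--Gordon breathers in \cite{De,BMW,GGSZ}, near the sine--Gordon breather or at small amplitude.

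The second ingredient is a Lyapunov functional, which works for every $f$. If $u$ decreases from a maximum of constant height $M$ to $0$, then the integral of $(M-u)$ times the action density over this flank is monotone in time. This gives Theorem \ref{thm:A}.

The third ingredient extends the monotonicity formulas of Martel--Merle to regions where $u$ is large. We apply Theorem \ref{thm:A} to the weak limits of $u$. It follows that a suitable combination of mass and energy, to the right of a line of speed $\sigma$, decreases on average. The errors here are not integrable in time. We deal with them by minimizing over all lines, and by choosing $\sigma$ where the minimum is differentiable, in the spirit of Struwe's monotonicity trick \cite{St}.

Section \ref{sec:pre} contains preliminaries and Section \ref{sec:lin} the linear estimates. In Section \ref{sec:fgr} we prove radiation damping and in Section \ref{sec:rig} we prove Theorem \ref{thm:A}. Section \ref{sec:prof} gives the averaged monotonicity and Section \ref{sec:bar} the main barrier argument. Theorem \ref{thm:B} is proved in Section \ref{sec:res}.

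\section{Notation and preliminary results}\label{sec:pre}

Equation \eqref{gkdv} is invariant under $(t,x)\mapsto(-t,-x)$, which we call \textit{reflection}. We use the densities and fluxes
\begin{gather*}
p=\tfrac12u^2,\qquad e=\tfrac12u_x^2-F(u),\qquad h_\kappa=e+\kappa p,\qquad q=u_{xx}+f(u),\\
j_P=-\tfrac32u_x^2+uf(u)-F(u),\qquad j_E=-\tfrac12q^2-u_{xx}^2+f'(u)u_x^2 .
\end{gather*}
Smooth solutions satisfy
\begin{equation}\label{cons}
p_t+(uq-\tfrac12u_x^2-F(u))_x=0,\qquad e_t-(u_xu_t+\tfrac12q^2)_x=0 .
\end{equation}
We need the following standard facts from \cite{Ka,KPV}, see also \cite{MM08}.
\begin{itemize}
\item The equation is locally well posed in $H^1$, with a time of existence depending only on the norm of the data, and $\bP,\bE$ are conserved. By a solution we mean one given by this theory.
\item If $\psi(x)$ is smooth and $\psi'$ is a Schwartz function, then
\begin{equation}\label{kato}
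\frac d{dt}\int\psi p=\int(\psi'j_P+\psi'''p),\qquad
\frac d{dt}\int\psi e=\int(\psi'j_E+\tfrac12\psi'''u_x^2).
\end{equation}
In particular, if $u$ is bounded in $H^1$, then $\iint u_{xx}^2$ is bounded uniformly over the unit squares of the $(t,x)$ plane.
\item Let $u_n$ be solutions, uniformly bounded in $H^1$ on intervals which exhaust $\R$. Then a subsequence converges locally uniformly to a solution $U$, because the norms of the local theory pass to weak limits. We call $U$ a \textit{profile}. By the bound on $u_{xx}$, we may also assume that
\begin{equation}\label{strong}
u_n(t)\to U(t)\ \text{ in } H^1_{loc}\text{ for a.e. }t .
\end{equation}
\end{itemize}
From now on $\psi(x)=(1+e^{-ax})^{-1}$, where $a>0$ is a parameter, and
\[
P(t,y)=\int\psi(x-y)p\,dx,\quad E(t,y)=\int\psi(x-y)e\,dx,\quad H_\kappa=E+\kappa P .
\]
The next lemma is the almost monotonicity of Martel--Merle.

\begin{lemma}\label{lem:mono}
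Given $a,\kappa>0$ there is $\delta>0$ such that $h_\kappa\ge\frac14(u_x^2+\kappa u^2)$ where $|u|\le\delta$, and such that the following holds. Let $u$ be a solution bounded in $H^1$ and let $\gamma$ be Lipschitz with $\gamma'\ge4a^2$. Let $d(t)$ be the distance from $\gamma(t)$ to $\{x:|u(t,x)|>\delta\}$. Then
\[
\frac d{dt}P(t,\gamma(t))\le Ce^{-ad(t)},\qquad \frac d{dt}H_\kappa(t,\gamma(t))\le Ce^{-ad(t)} .
\]
\end{lemma}
\begin{proof}
Use \eqref{kato} and $|\psi'''|\le a^2\psi'$. Since $f(s)=O(s^2)$, the integrands are nonpositive where $|u|\le\delta$. Elsewhere they are at most $C\psi'\cdot(u^2+u_x^2)$, and $\psi'\lesssim e^{-ad(t)}$.
\end{proof}

\begin{lemma}[cf.\ \cite{LM}]\label{lem:exp}
If $U$ is non dispersive, then $e^{b|x|}U\in L^\infty_{loc}(\R,L^2)$ for some $b>0$.
\end{lemma}
\begin{proof}
Take $8a^2=\beta$. By \eqref{nd} and the $H^1$ bound, there is $t_*$ such that $|U|\le\delta$ for $t\le t_*$ and $x\ge\beta t$. Let $t_0\le t_*$ and $y>0$. Integrating Lemma \ref{lem:mono} over $(-\infty,t_0]$ along $\gamma(t)=\beta t_0+y+\frac\beta2(t-t_0)$, we get $P(t_0,\beta t_0+y)\lesssim e^{-ay}$. Letting $y\to\infty$ gives $\int e^{ax}U(t_0)^2<\infty$. This bound propagates forward in time by \eqref{kato} and Gronwall's inequality. The weight $e^{-ax}$ is treated by reflection.
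\end{proof}

Genericity enters only through the following form of Fort's theorem \cite{Fo}.

\begin{lemma}\label{lem:fort}
Let $Y$ be a separable metric space and let $\cK\subset\cF\times Y$. Suppose that every sequence $(f_i,y_i)\in\cK$ with $f_i$ convergent has a subsequence which converges in $\cK$. Then the following holds for all $f$ in a residual set. If $(f,y)\in\cK$ and $\mathcal N$ is a neighborhood of $y$, then for every $\tilde f$ near $f$ there is $\tilde y\in\mathcal N$ with $(\tilde f,\tilde y)\in\cK$.
\end{lemma}
\begin{proof}
Let $B$ run over the closed balls with rational radii and centers in a countable dense set. The sets $\{f:(f,y)\in\cK\text{ for some }y\in B\}$ are closed. So their boundaries are nowhere dense. Any $f$ outside all these boundaries has the stated property.
\end{proof}

\section{Linear estimates}\label{sec:lin}

For $b>0$ let $\|Z\|_{H^s_b}=\|e^{bx}Z\|_{H^s}+\|e^{-bx}Z\|_{H^s}$ and $L^2_b=H^0_b$. As observed by Kato \cite{Ka}, exponential weights make the Airy equation parabolic.

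\begin{lemma}\label{lem:par}
Let $I'\Subset I$ be bounded open intervals and let $Z_t+Z_{xxx}+(G_1+G_2)_x=0$ on $I\times\R$. If $G_2=0$, $1\le r\le\infty$ and $s\le s'<s+1$, then
\[
\|Z\|_{L^r(I',H^{s'}_b)}\lesssim\|Z\|_{L^r(I,H^s_b)}+\|G_1\|_{L^r(I,H^s_b)} .
\]
If $r=2$, $s'\le0$ and $G_2$ is supported in $|x|\le R$, the estimate holds with $C_R\|G_2\|_{L^{7/5}(I,L^1)}$ added on the right.
\end{lemma}
\begin{proof}
Let $\theta\in C_c^\infty(I)$ equal $1$ on $I'$. Then $z=\theta e^{bx}Z$ solves
\[
z_t+(\partial_x-b)^3z=\theta'e^{bx}Z-(\partial_x-b)\big(\theta e^{bx}(G_1+G_2)\big).
\]
For bounded $t>0$, the symbol of the propagator is $O(e^{-3b\xi^2t})$. We have
\[
\|\langle\xi\rangle^{1+s'-s}e^{-3b\xi^2t}\|_{L^\infty_\xi}\lesssim t^{-(1+s'-s)/2},\qquad
\|\langle\xi\rangle e^{-3b\xi^2t}\|_{L^2_\xi}\lesssim t^{-3/4}.
\]
The first bound is in $L^1_{loc}$ and the second in $L^{14/11}_{loc}$. Duhamel's formula and Young's inequality give the estimate for $z$. For the weight $e^{-bx}$ we solve backward in time.
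\end{proof}

Let $\cK_n$ be the set of pairs $(f,U)$, where $f\in\cF$ and $U$ solves \eqref{gkdv} on $(-1,1)\times\R$ with
\[
\sup_{|t|<1}\big(\|U(t)\|_{H^1}+\|U(t)\|_{L^2_b}\big)\le n,\qquad b=1/n .
\]

\begin{lemma}\label{lem:smooth}
Let $(f,U)\in\cK_n$ and $I\Subset(-1,1)$. Then every derivative $\partial_t^i\partial_x^lU$ lies in $L^\infty(I,L^2_b)$, with a bound which depends on $f$ only through finitely many derivatives on $[-n,n]$. In particular, $\cK_n$ satisfies the hypothesis of Lemma \ref{lem:fort} with $Y=C^\infty((-1,1)\times\R)$.
\end{lemma}
\begin{proof}
Write $f(U)=Uf_1(U)$ with $f_1$ smooth. For $s\ge0$, multiplication by $f_1(U)$ is bounded on $H^s_b$ when $U$ is bounded in $H^{\max(s,1)}$. Moreover $H^s_b\subset H^s$. So we can apply Lemma \ref{lem:par} repeatedly, with $G_1=f(U)$, $r=\infty$ and $s=0,\frac12,1,\dots$ Time derivatives are given by the equation. The last assertion follows from the Arzel\`a--Ascoli theorem and Fatou's lemma.
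\end{proof}

The next lemma replaces the nonvanishing of the Fermi Golden Rule coefficient.

\begin{lemma}\label{lem:osc}
Let $\Gamma$ be an embedded $C^{12}$ curve in the $(t,x)$ plane and let $\alpha\in C^{10}_c(\Gamma)$. Near a point where $\Gamma$ is tangent to the $x$ direction, write it as $t=T(x)$. Suppose that $(T'',T''')\ne(0,0)$ at all such points, and that $\alpha T''\neq0$ at one of them. Then $A(\xi)=\int_\Gamma\alpha\,e^{-i(\xi x+\xi^3t)}$ satisfies $\int_1^\infty|\xi A(\xi)|^2d\xi=\infty$.
\end{lemma}
\begin{proof}
There are finitely many tangency points $(t_j,x_j)$ in the support of $\alpha$. The rest of $\Gamma$ contributes $O(\xi^{-3})$, by an integration by parts in $t$. Near $(t_j,x_j)$ we parametrize $\Gamma$ by $t=t_j\pm r^l$, $x=x_j+X(r)$, where $l\in\{2,3\}$ and $X(0)=0$. Put $r=\xi^{-3/l}y$ and $\vartheta_j=\xi x_j+\xi^3t_j$. The contribution of this piece is
\[
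\xi^{-3/l}e^{-i\vartheta_j}\int e^{\mp iy^l}B(y)\,dy,\qquad B(y)=\tilde\alpha(\xi^{-3/l}y)\,e^{-i\xi X(\xi^{-3/l}y)},
\]
where $\tilde\alpha(0)$ is a nonzero multiple of $\alpha(t_j,x_j)$. We have
\[
B=\tilde\alpha(0)+O(\xi^{-1/2}\langle y\rangle)\ \text{ if } l=2,\qquad
B=\tilde\alpha(0)e^{-iX'(0)y}+O(\xi^{-1}\langle y\rangle^2)\ \text{ if } l=3,
\]
and the first three derivatives of the remainders obey the same bounds. Three integrations by parts for $|y|\ge1$ give
\[
\xi A(\xi)=\sum_{l_j=3}d_je^{-i\vartheta_j}+\xi^{-1/2}\sum_{l_j=2}d_j'e^{-i\vartheta_j}+O(\xi^{-1}),
\]
with some $d_j'\ne0$. For $i\ne j$, the mean of $e^{i(\vartheta_i-\vartheta_j)}$ over $[R,2R]$ tends to $0$ as $R\to\infty$. Hence $\int_R^{2R}|\xi A|^2$ tends to infinity if some $d_j\neq0$, and otherwise it stays bounded away from $0$.
\end{proof}

\section{Radiation damping}\label{sec:fgr}

Let $\cG$ be the intersection over $n$ of the residual sets which Lemma \ref{lem:fort} associates to $\cK_n$.

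\begin{proposition}\label{prop:fgr}
Let $f\in\cG$ and $(f,U)\in\cK_n$. Then there is no point at which
\begin{equation}\label{bad}
U\ne0,\qquad U_x=0,\qquad U_{xx}\neq0,\qquad U_t\ne0 .
\end{equation}
\end{proposition}
\begin{proof}
Suppose that \eqref{bad} holds at $(t_0,x_0)$. Then it holds along an arc of $\{U_x=0\}$ on which $U$ is strictly monotone. By Sard's theorem we may thus assume that $\ell=U(t_0,x_0)$ is a regular value of $U$. Fix an open interval $I\Subset(-1,1)$ containing $t_0$. Fix $R$ such that $|V|<|\ell|/2$ on $|x|\ge R-1$ for all $(\tilde f,V)\in\cK_n$.

By the equation, $U_{xxx}=-U_t$ wherever $U_x=0$. So there are $\rho>0$ and a closed neighborhood $\mathcal N$ of $U$ in $C^3(\bar I\times[-R,R])$ such that each $V\in\mathcal N$ satisfies
\begin{equation}\label{type}
|V_x|+\min(|V_t|,|V_{xxx}|)\ge\rho\quad\text{on }\{|V-\ell|\le\rho\}.
\end{equation}
The Jacobian of $(U,U_x)$ at $(t_0,x_0)$ is $U_tU_{xx}\neq0$. Hence, for $\mathcal N$ small, each $V\in\mathcal N$ satisfies \eqref{bad} at a point of $\{V=\ell\}$ close to $(t_0,x_0)$.

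We now perturb $f$ at the level $\ell$. Let $\delta_\eta\ge0$ be a smooth approximate identity supported in $[-\eta,\eta]$. Let $\chi$ be a smooth cutoff, equal to $1$ near $\ell$ and supported in $|s-\ell|<|\ell|/2$. Put
\[
g_\eta(s)=\chi(s)\int_{-\infty}^s\frac{(s-r)^{k-1}}{(k-1)!}\,\delta_\eta(r-\ell)\,dr .
\]
As $\eta\to0$, $g_\eta$ is bounded in $C^{k-1}$ and $g_\eta^{(k)}=\delta_\eta(\cdot-\ell)+O(1)$. A basic neighborhood of $f$ in $\cF$ involves only finitely many derivatives. So we can fix $k$ large, and then $\varepsilon>0$ small, in such a way that Lemma \ref{lem:fort} applies to $f_\eta=f+\varepsilon g_\eta$ for all small $\eta$. We obtain $U_\eta\in\mathcal N$ with $(f_\eta,U_\eta)\in\cK_n$.

In the rest of the proof, bounded means bounded uniformly in $\eta$. By Lemma \ref{lem:smooth} each $U_\eta$ is smooth. For $k$ large, $U_\eta$ and $f_\eta'(U_\eta)$ are bounded in $C^{13}(\bar I\times\R)$. Set
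\[
Z_i=\partial_t^iU_\eta,\qquad G=\varepsilon\,\delta_\eta(U_\eta-\ell)Z_1^k .
\]

\begin{claim}\label{cl:G}
$G$ is bounded in $L^{7/5}(I,L^1)$.
\end{claim}
\begin{proof}
By Minkowski's inequality, it is enough to bound $\int\delta(U_\eta-\ell')\,dx$ in $L^{7/5}(I)$, uniformly for $\ell'$ near $\ell$. Cover $\bar I\times[-R,R]$ by small squares. A square where $|\partial_xU_\eta|\gtrsim1$ contributes a bounded function. In the other squares, by \eqref{type}, the level set is a graph $t=T(x)$ with $|T''|\gtrsim1$ or $|T'''|\gtrsim1$. Such a $T$ has at most three intervals of monotonicity, and $|\{|T'|\le r\}|\lesssim r^{1/2}$. So the $7/5$-th power of the norm is controlled by $\int|T'|^{-2/5}dx\lesssim1$.
\end{proof}

\begin{claim}\label{cl:Z}
On compact subintervals of $I$, the functions $Z_k$ and $\partial_t^kf_\eta(U_\eta)-G$ are bounded in $L^2_tL^2_b$.
\end{claim}
\begin{proof}
For $i\ge1$ we have
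\begin{equation}\label{Zi}
\partial_tZ_i+\partial_x^3Z_i+\partial_x\big(f_\eta'(U_\eta)Z_i+N_i\big)=0,
\end{equation}
where $N_i$ is a linear combination of terms $f_\eta^{(l)}(U_\eta)Z_{i_1}\cdots Z_{i_l}$ with $l\ge2$, all $i_r\ge1$ and $\sum i_r=i$.

We first show that $Z_i$ is bounded in $L^\infty_tH^{3/4}_b\subset L^\infty_{t,x}$ for $i<k$, shrinking the time interval slightly at each step. This is true for $i=0$. Assume it for all indices less than $i$, where $i\le k$. The equation for $Z_{i-1}$ then bounds $Z_i$ in $L^\infty_tH^{-3}_b$. If $i<k$, then $N_i$ is bounded in $L^\infty_tL^2_b$. Multiplication by $f'_\eta(U_\eta)$ is bounded on $H^s_b$ for $|s|\le3$. So five applications of Lemma \ref{lem:par} to \eqref{Zi}, each gaining $3/4$ of a derivative, close the induction.

For $i=k$, the only unbounded coefficient is $f_\eta^{(k)}$. Hence $N_k-G$ is bounded in $L^\infty_tL^2_b$. We apply Lemma \ref{lem:par} four times, with $r=2$ and $G_2=G$, and use Claim \ref{cl:G}. This bounds $Z_k$ in $L^2_tL^2_b$, and the claim follows.
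\end{proof}

For a function $Y(t,x)$ put $\widetilde Y(\xi)=\iint Ye^{-i(\xi x+\xi^3t)}dx\,dt$. Minkowski's inequality in $x$ and Plancherel's theorem in $t$ give
\[
\|\xi\widetilde Y\|_{L^2_\xi}\lesssim\|Y\|_{L^1_xL^2_t}\lesssim\|Y\|_{L^2_tL^2_b}.
\]
Let $\theta\in C_c^\infty(I)$ equal $1$ on a large compact subinterval. Testing \eqref{Zi}, with $i=k$, against $\theta e^{-i(\xi x+\xi^3t)}$, we find
\[
i\xi\,\big(\theta\,\partial_t^kf_\eta(U_\eta)\big)^{\sim}=(\theta'Z_k)^{\sim}.
\]
By Claim \ref{cl:Z}, $\int_1^\infty|\xi\,\widetilde{\theta G}|^2d\xi$ is bounded.

Along a sequence $\eta\to0$, $U_\eta$ converges in $C^{12}_{loc}$ to some $V\in\mathcal N$. Then $\widetilde{\theta G}$ converges pointwise to the function $A$ of Lemma \ref{lem:osc}, with
\[
\Gamma=\{V=\ell\},\qquad \alpha=\varepsilon\,\theta\,V_t^k/|\nabla_{t,x}V| .
\]
By Fatou's lemma, $\int_1^\infty|\xi A|^2<\infty$. But the hypotheses of Lemma \ref{lem:osc} hold, by \eqref{type} and because $V$ satisfies \eqref{bad} at a point of $\Gamma$ near $(t_0,x_0)$. This is a contradiction.
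\end{proof}

\section{Rigidity}\label{sec:rig}

Let $U$ be non dispersive. By Lemma \ref{lem:exp}, each time translate of $U$ gives an element of some $\cK_n$. So $U$ is smooth, and its derivatives decay exponentially in $x$, locally uniformly in $t$. Theorem \ref{thm:A} thus follows from Proposition \ref{prop:fgr} and the next result, in which $f\in\cF$ is arbitrary.

\begin{proposition}\label{prop:rig}
Let $U\ne0$ be non dispersive, and suppose that \eqref{bad} holds at no point. Then $U$ is a soliton.
\end{proposition}
\begin{proof}
Call $\ell\ne0$ \textit{good} if it is a regular value of $U:\R^2\to\R$. Almost every $\ell$ is good. If $U_x=0$ at a point of a good level set, then $U_{xx}=0$ and $U_{xxx}=-U_t\neq0$ there. So near each of its points this smooth curve is a continuous graph over the $t$ axis. It is bounded on bounded time intervals. Therefore it consists of finitely many disjoint continuous graphs defined for all $t\in\R$, which we call \textit{good curves}.

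Good curves do not cross, and a continuous function which takes almost every value at most once is monotone. This gives the following principle.
\begin{quote}
$(*)$ If $U(t,\cdot)$ is monotone between two good curves, or to the right of one, at some time, then this is so at all times.
\end{quote}
For $M\ne0$ put $c(M)=2F(M)/M^2$, and let $\beta$ be as in \eqref{nd}.

\begin{claim}\label{cl:end}
Let $J$ be a maximal interval on which $U(0,\cdot)$ is monotone and not constant. Suppose that $U(0,\cdot)$ takes the value $M\neq0$ at an endpoint of $J$. Let $x_\ell(t)$ be the good curve of level $\ell$ which starts in $J$, and let $X(t)=\lim_{\ell\to M}x_\ell(t)$. Then $U_x(t,X(t))=0$, $c(M)\ge\beta$ and
\begin{equation}\label{speed}
X(t)-X(t')=c(M)(t-t')+O(1+|t-t'|^{1/2}).
\end{equation}
\end{claim}
\begin{proof}
The limit exists because $x_\ell(t)$ is monotone in $\ell$ and locally bounded, and $U(t,X(t))=M$. Suppose $U_x(t,X(t))\ne0$ for some $t$. Then $U(t,\cdot)$ is monotone between $x_\ell$ and a good curve whose level lies beyond $M$. By $(*)$ this contradicts the maximality of $J$.

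We integrate \eqref{cons} over $x>x_\ell(t)$. Since $U_x\,dx=-U_t\,dt$ along the curve, Stokes' theorem gives the following identities, in integrated form, with $c=c(\ell)$:
\begin{align*}
\frac d{dt}\int_{x_\ell}^\infty h_c\,dx&=-\tfrac12(q-c\ell)^2-\tfrac12U_x(U_t+cU_x),\\
\frac d{dt}\Big(\int_{x_\ell}^\infty p\,dx+\frac{\ell^2}2(x_\ell-ct)\Big)&=\ell(q-c\ell)-\tfrac12U_x^2 .
\end{align*}
The right hand sides are evaluated on the curve. As $\ell\to M$, the terms containing $U_x$ disappear by dominated convergence. Since $U$ is bounded in $H^1$, the first identity shows that $q(t,X(t))-c(M)M$ belongs to $L^2(\R)$. The second then gives \eqref{speed}. Finally, $X(t)\ge\beta t$ for large $t$ by \eqref{nd}, so $c(M)\ge\beta$.
\end{proof}

Choose $m_0>0$ such that $c(M)<\beta$ for $0<|M|\le m_0$. By Claim \ref{cl:end}, $UU_x\le0$ at time $0$ on any right half line where $|U|\le m_0$. Indeed, a point with $UU_x>0$ would lie in an interval $J$ whose right end value satisfies $0<|M|\le m_0$. As $U(0)\ne0$, there is a last point where $|U(0,\cdot)|=m_0$, and $U(0,\cdot)$ is monotone to its right.

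We apply Claim \ref{cl:end} to the maximal half line of monotonicity. Replacing $U$ by $-U$ and $f(s)$ by $-f(-s)$ if necessary, we may assume $M>0$. By $(*)$, at all times $U(t,\cdot)$ decreases from $M$ to $0$ on $[X(t),\infty)$. Put
\[
c=c(M),\quad W(s)=\tfrac c2s^2-F(s),\quad w=U_{xx}-W'(U),\quad \zeta=\tfrac12U_x^2-W(U),
\]
and define
\[
\Lambda(t)=\int_{X(t)}^\infty(M-U)\Big(\frac12U_x^2+W(U)\Big)dx .
\]

\begin{claim}\label{cl:lyap}
We have $\displaystyle\Lambda'(t)=-\frac32\int_{X(t)}^\infty|U_x|\,w^2dx$ in the sense of distributions.
\end{claim}
\begin{proof}
With $D=\partial_t+c\partial_x$ we have
\[
DU=-w_x,\qquad Dh_c=(\tfrac12w^2-U_xw_x)_x,\qquad \zeta_x=U_xw .
\]
Since $\ell-U$ vanishes on $x_\ell$,
\begin{align*}
\frac d{dt}\int_{x_\ell}^\infty(\ell-U)h_c\,dx
&=\int_{x_\ell}^\infty\big(w_xh_c+\tfrac12U_xw^2-U_x^2w_x\big)dx\\
&=\int_{x_\ell}^\infty\big(\tfrac12U_xw^2-w_x\zeta\big)dx
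=\frac32\int_{x_\ell}^\infty U_xw^2dx+(w\zeta)(t,x_\ell).
\end{align*}
Now let $\ell\to M$. We have $\zeta(t,X(t))=0$, because $U_x(t,X(t))=0$ and $W(M)=0$.
\end{proof}

Since $\Lambda$ is bounded, there are times $t_n\to-\infty$ at which $\int_X^\infty|U_x|w^2\to0$. From $\zeta_x=U_xw$ and $\int_X^\infty|U_x|=M$ we obtain
\begin{equation}\label{zeta}
\sup_{x\ge X(t_n)}|\zeta(t_n,x)|\to0 .
\end{equation}
In particular $W\ge0$ on $[0,M]$. Completing the square, as in the Bogomolny bound, we get
\begin{equation}\label{bog}
\Lambda(t)=\Lambda_*+\frac12\int_{X(t)}^\infty(M-U)\big(U_x+\sqrt{2W(U)}\big)^2dx,
\end{equation}
where $\Lambda_*=\int_0^M(M-s)\sqrt{2W(s)}\,ds$.

\begin{claim}\label{cl:lim}
$\Lambda(t_n)\to\Lambda_*$.
\end{claim}
\begin{proof}
By \eqref{zeta}, the part of the integral in \eqref{bog} over $[X,X+R]$ tends to $0$ for each $R$. It remains to show that $\int_{X+R}^\infty(U^2+U_x^2)$ is small for large $R$, uniformly in $n$.

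Monotonicity and the $L^2$ bound give $U(t,X(t)+R)\lesssim R^{-1/2}$ for all $t$. By \eqref{zeta}, $U_x(t_n,\cdot)$ is bounded on $[X,\infty)$. So $\int_{X+R}^\infty U_x^2\lesssim R^{-1/2}$ at these times.

For the mass, apply Lemma \ref{lem:mono} on $(-\infty,t_n]$ with $8a^2=\beta$ and $\gamma(t)=X(t_n)+R+\frac\beta2(t-t_n)$. By \eqref{speed} and $c\ge\beta$, we have $d(t)\ge R+\frac\beta4(t_n-t)-C$. By \eqref{nd}, $P(t,\gamma(t))\to0$ as $t\to-\infty$. Hence $P(t_n,X(t_n)+R)\lesssim e^{-aR}$.
\end{proof}

The function $\Lambda$ is nonincreasing and at least $\Lambda_*$. So Claim \ref{cl:lim} gives $\Lambda\equiv\Lambda_*$. Take a good $\ell\in(0,M)$ so small that $W>0$ on $(0,\ell]$. By \eqref{bog}, $U_x=-\sqrt{2W(U)}$ for $x>x_\ell(t)$. In this region $w=0$, and so $v=U_t+cU_x$ vanishes.

The smooth function $v$ solves $v_t+v_{xxx}+(f'(U)v)_x=0$. By the unique continuation theorem of Saut--Scheurer \cite{SS}, a smooth solution of such an equation which vanishes on an open set vanishes on every line $t=\mathrm{const}$ meeting that set. Therefore $v\equiv0$, and $U$ is a soliton of speed $c$.
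\end{proof}

\section{Nonlinear profiles and averaged monotonicity}\label{sec:prof}

From now on $f\in\cG$ satisfies \eqref{H}.

\begin{lemma}\label{lem:sol}
For each $c>0$ there is a unique soliton profile $Q_c$ up to translations. The function $\kappa(c)=-\bE(Q_c)/\bP(Q_c)$ is positive, continuous and strictly increasing. Moreover, $\int j_P\,dx\ge-4\bE(u)$ for all $u\in H^1$.
\end{lemma}
\begin{proof}
A profile of speed $c$ satisfies $(Q')^2=Q^2(c-2Q^3\Phi(Q))$. The function $c(M)=2M^3\Phi(M)$ is negative for $M<0$. It maps $(0,\infty)$ onto itself with positive derivative. This gives existence and uniqueness, and the profile with maximum $M$ has mass
\[
\bP=M^{1/2}\int_0^1\frac{y\,dy}{\sqrt{2\Delta}},\qquad
\Delta=\int_y^1r^2\big(3\Phi(Mr)+Mr\Phi'(Mr)\big)dr .
\]
By \eqref{H}, $\Delta\sim1-y$ and $|M\partial_M\Delta|\lesssim\varepsilon_0\Delta$. So $M\,d\bP/dM=(\frac12+O(\varepsilon_0))\bP>0$. Since $Q_c$ is a critical point of $\bE+c\bP$, we have $d\bE=-c\,d\bP$ along the family. Both $\bP$ and $\bE$ tend to $0$ as $c\to0$. Thus $\kappa(c)$ is the mean of the speed over $(0,c)$ for the positive measure $d\bP$, which gives its properties. Finally, $sf-F=4F+s^6\Phi'\ge4F$, so $j_P\ge-4e$.
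\end{proof}

We write $\mathbb H_\kappa=\bE+\kappa\bP$. A \textit{step} is a smooth nondecreasing function $\phi$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$.

\begin{proposition}\label{prop:avg}
Let $U$ be a solution bounded in $H^1$ on $\R$. Let $\sigma>0$, $\kappa=\kappa(\sigma)$, and let $\phi$ be a step. Then
\begin{align}
\limsup_{T\to+\infty}\int\phi(x/T-\sigma)\,h_\kappa(T,x)\,dx&\le\phi(0)\,\mathbb H_\kappa(U),\label{fw}\\
\liminf_{T\to+\infty}\int\phi(x/T+\sigma)\,h_\kappa(-T,x)\,dx&\ge\phi(0)\,\mathbb H_\kappa(U).\label{bw}
\end{align}
\end{proposition}
\begin{proof}
Inequality \eqref{bw} follows from \eqref{fw} by reflection, so we prove \eqref{fw}. Let $\mathcal Y$ be the closure of the set of space--time translates of $U$, for locally uniform convergence. It is a compact metrizable space of solutions. For a function $\Theta$ on $\mathcal Y\setminus\{0\}$ put
\[
\nu_T(\Theta)=\frac1T\int_0^T\!\!\int\phi'\Big(\frac{x-\sigma t}T\Big)\,\Theta\big(U(t+\cdot,x+\cdot)\big)\,dx\,dt .
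\]
We regard local densities as functions on $\mathcal Y$ by evaluating them at the origin. Let
\[
\mathcal D=j_E+\kappa j_P-\sigma h_\kappa,\qquad \mathcal M=u^2+u_x^2+u_{xx}^2 .
\]
By \eqref{kato}, the integral in \eqref{fw} equals $\phi(0)\mathbb H_\kappa(U)+\nu_T(\mathcal D)+o(1)$. In particular $\nu_T(\mathcal D)$ is bounded. Since $\mathcal D\le-u_{xx}^2+C(u^2+u_x^2)$, so is $\nu_T(\mathcal M)$.

For each $z\in\R^2$, the integral of $V\mapsto V(z)^2$ with respect to $\nu_T$ is bounded. So the $\nu_T$ are uniformly locally finite on $\mathcal Y\setminus\{0\}$. Take a sequence $T\to\infty$ which realizes the upper limit in \eqref{fw}, and along which $\nu_T$ converges vaguely to a measure $\nu$. Since the weights vary on the scale $T$, $\nu$ is invariant under translations in $t$ and $x$. By lower semicontinuity of local averages of $\mathcal M$, we have $\nu(\mathcal M)<\infty$. The proposition follows from the next two claims.

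\begin{claim}
$\lim\nu_T(\mathcal D)\le\nu(\mathcal D)$.
\end{claim}
\begin{proof}
Let $0\le\chi_r\le1$ be continuous, with $\chi_r(s)=0$ for $|s|\le r/2$ and $\chi_r(s)=1$ for $|s|\ge r$. For small $r$ we have $\mathcal D\le\chi_r(u)\mathcal D$. Let $\Theta_r(V)$ be the integral of $\chi_r(V)\mathcal D[V]$ over the unit square. This function is bounded and has compact support in $\mathcal Y\setminus\{0\}$. It is upper semicontinuous, because along convergent sequences $V_x$ converges strongly and $V_{xx}$ weakly in $L^2_{loc}$.

In a unit time interval, only boundedly many unit squares meet $\{|U|\ge r/2\}$. Hence $\nu_T(\chi_r\mathcal D)=\nu_T(\Theta_r)+o(1)$. It follows that $\lim\nu_T(\mathcal D)\le\nu(\Theta_r)=\nu(\chi_r\mathcal D)$. We let $r\to0$, using $|\mathcal D|\lesssim\mathcal M$ and the fact that $\mathcal D[V]=0$ a.e.\ on $\{V=0\}$.
\end{proof}

\begin{claim}
$\nu(\mathcal D)\le0$.
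\end{claim}
\begin{proof}
For $V\neq0$ define its center $X(t)$ by $P(t,X(t))=\frac12\bP(V)$. By invariance in $x$, we have $\nu=\mu\otimes dx$, where $\mu$ is a measure on $\{V:X(0)=0\}$. Time translation followed by recentering preserves $\mu$. As $\int\bP\,d\mu=\nu(p)<\infty$, the invariant sets $\{\bP\ge r\}$, $r>0$, have finite measure. So Birkhoff's theorem applies. For $\mu$-a.e.\ $V$, the functions
\[
\int j_P\,dx,\qquad \int j_E\,dx,\qquad \int_{|x-X(t)|>R}\mathcal M\,dx\quad(R=0,1,2,\dots)
\]
have time averages, which are the same for $t\to+\infty$ and $t\to-\infty$. Call them $v\,\bP(V)$, $K$ and $N_R$. We have $N_R\to0$ as $R\to\infty$, for a.e.\ $V$.

Fix such a $V$. For $|\tau|\le1$ let $p^L_\tau$ be the image of the measure $p(L\tau,x)dx$ under $x\mapsto x/L$. By \eqref{kato}, these measures are tight and weakly equicontinuous in $\tau$. So along a subsequence of any sequence $L\to\infty$ they converge, uniformly in $\tau$. Since $N_R\to0$, the limit is a point mass for a.e.\ $\tau$, and hence for all $\tau$. Its position $\xi(\tau)$ is continuous, $\xi(0)=0$, and $X(L\tau)/L\to\xi(\tau)$ uniformly.

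For the same reason, the rescaled densities $e$, $j_P$, $j_E$ converge, as distributions in both variables, to $\bE(V)$, $v\bP(V)$, $K$ times the unit mass at $\xi(\tau)$. Passing to the limit in \eqref{kato}, we get $\xi(\tau)=v\tau$ and $K=v\,\bE(V)$. So the time average of $\int\mathcal D\,dx$ is
\begin{equation}\label{prod}
(v-\sigma)\big(\bE(V)+\kappa(\sigma)\bP(V)\big).
\end{equation}

If $v>0$, then $V$ is non dispersive, because its mass concentrates at $vt+o(|t|)$. By Theorem \ref{thm:A}, $V$ is a soliton of speed $v$. Then \eqref{prod} equals $(v-\sigma)(\kappa(\sigma)-\kappa(v))\bP(V)\le0$. If $v\le0$, Lemma \ref{lem:sol} gives $\bE(V)\ge0$, and \eqref{prod} is negative. Since $\nu(\mathcal D)$ is the integral of \eqref{prod} with respect to $\mu$, the claim is proved.
\end{proof}
This completes the proof of Proposition \ref{prop:avg}.
\end{proof}

\section{The main barrier argument}\label{sec:bar}

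Let $u_n$ be a sequence of solutions, uniformly bounded in $H^1$. A \textit{cut} is a sequence of points $(t_n,y_n)$, possibly defined only along a subsequence of indices, such that $u_n(t_n,y_n+\cdot)\to0$ locally uniformly and $(P,E)(t_n,y_n)$ converges. The limit is called the \textit{value} of the cut. We show that a minimizing cut starts a line which no large part of the solution ever reaches.

\begin{proposition}\label{prop:bar}
Let $\sigma>8a^2$, $\kappa=\kappa(\sigma)$, $T_n\in(0,\infty]$, and let $\delta$ be as in Lemma \ref{lem:mono}. Suppose that $(0,0)$ is a cut with value $(P_0,E_0)$, and put $H_0=E_0+\kappa P_0$. Assume the following.
\begin{quote}
{\rm(M)} If a cut with $t_n\le T_n$, $t_n\to\infty$ and $y_n/t_n\to\sigma$ has a value with $E+\kappa P\le H_0$, then this value is $(P_0,E_0)$.
\end{quote}
Then there are $R_n\to\infty$ such that, for large $n$, $|u_n|<\delta$ on
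\[
\Omega_n=\{0\le t\le T_n,\ |x-\sigma t|\le R_n+t/R_n\},
\]
and $H_\kappa(t,\sigma t)\le H_0+o(1)$ uniformly for $0\le t\le T_n$.
\end{proposition}
\begin{proof}
Every profile of $u_n$ vanishes at $t=0$, and hence identically. So we can choose $R_n\to\infty$ with $\sup_{|t|+|x|\le R_n^3}|u_n|\to0$. The second conclusion follows from the first by Lemma \ref{lem:mono}, since $\int_0^\infty e^{-a(R_n+t/R_n)}dt\to0$.

Suppose that the first conclusion fails along a subsequence. Let $(t_n,x_n)$ be an earliest point of $\Omega_n$ where $|u_n|=\delta$. Then $t_n\ge R_n^2$ for large $n$, and so $x_n/t_n\to\sigma$. Let $U$ be a profile of $u_n(t_n+\cdot,x_n+\cdot)$. We have $U\neq0$.

Let $(t,y)\in\Omega_n$ with $t_n/2\le t\le t_n$, and let $d$ be the distance from $y$ to the ends of the time slice of $\Omega_n$. We join $(0,0)$ to $(t,y)$ by following the line $x=\sigma t$, and then a segment of speed $\sigma/2$ or $3\sigma/2$. Lemma \ref{lem:mono} gives
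\begin{equation}\label{upper}
H_\kappa(t,y)\le H_0+Ce^{-ad}+o(1).
\end{equation}

Fix a time $s\le0$ at which \eqref{strong} holds. If $r_n\to\infty$ slowly enough, the points $(t_n+s,x_n\mp r_n)$ form two cuts, a left one and a right one, and
\begin{equation}\label{jump}
\text{left value}-\text{right value}=(\bP(U),\bE(U))\neq(0,0).
\end{equation}
We will show that both values satisfy $E+\kappa P\le H_0$, which contradicts (M). After passing to a subsequence, there are two cases.

\smallskip
\textit{Case 1: the distance from $x_n$ to the left end of its slice tends to infinity.} For $r_n$ slow enough, the left cut satisfies $E+\kappa P\le H_0$ by \eqref{upper}. Moreover, $|U|\le\delta$ on $\{t\le0,\ x\le\sigma t\}$.

Let $\sigma'>\sigma$ and take a step with $\phi(0)=0$ and $\phi(\sigma'-\sigma)=1$. At time $-T$ we have $h_{\kappa(\sigma')}\ge0$ on the support of $1-\phi(x/T+\sigma')$. Together with \eqref{bw} for the speed $\sigma'$, this gives $\mathbb H_{\kappa(\sigma')}(U)\ge0$. Letting $\sigma'\to\sigma$, we get $\mathbb H_\kappa(U)\ge0$. By \eqref{jump}, the right cut also satisfies $E+\kappa P\le H_0$.

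\smallskip
\textit{Case 2: this distance is bounded.} Now \eqref{upper} applies to the right cut, which therefore has the value $(P_0,E_0)$ by (M). Moreover, $|U|\le\delta$ on $\{t\le0,\ x\ge\sigma t\}$. For $y>0$, write \eqref{upper} at the point $(t_n+s,x_n+\sigma s+y)$, subtract $H_\kappa$ at the right cut, and let $n\to\infty$. We find
\[
\int\psi(x-\sigma s-y)\,h_\kappa[U](s,x)\,dx\lesssim e^{-ay}.
\]
By the lower bound on $h_\kappa$ in Lemma \ref{lem:mono}, it follows that
\[
\|U(s)\|^2_{H^1(x>\sigma s+y)}\lesssim e^{-ay}.
\]
This holds with a uniform constant for a.e.\ $s\le0$, and by continuity for all $s\le0$.

Let $0<\sigma'<\sigma$ and take a step with $\phi((\sigma'-\sigma)/2)=0$ and $\phi(0)=1$. Then the left hand side of \eqref{bw}, for the speed $\sigma'$, is zero. Hence $\mathbb H_{\kappa(\sigma')}(U)\le0$, and in the limit $\mathbb H_\kappa(U)\le0$. By \eqref{jump}, the left cut also satisfies $E+\kappa P\le H_0$.
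\end{proof}

\section{Soliton resolution}\label{sec:res}

We prove Theorem \ref{thm:B}. Fix $a>0$. We consider only speeds larger than $8a^2$, which is enough since $a$ is arbitrary. In this section, a cut of $u$ is a cut for the constant sequence $u_n=u$ with $t_n\to+\infty$. Call a speed $\sigma$ \textit{empty} if, for some $\epsilon>0$,
\[
\|u(t)\|_{H^1(|x-\sigma t|<\epsilon t)}\to0\quad\text{as }t\to+\infty .
\]

Large speeds cause no difficulty. Take $\kappa$ so large that $h_\kappa\gtrsim u_x^2+u^2$ everywhere. For $\bar c$ large, \eqref{kato} shows that $H_\kappa(t,y+\bar ct)$ is nonincreasing for every $y$. So $H_\kappa(t,(\bar c+1)t)\le H_\kappa(0,t)$, and
\begin{equation}\label{far}
\|u(t)\|_{H^1(x>(\bar c+1)t)}\to0 .
\end{equation}

\begin{claim}\label{cl:wedge}
Let $\delta$ be as in Lemma \ref{lem:mono}, for some $\kappa$. If $|u|\le\delta$ on a wedge $|x-\sigma t|\le\epsilon t$ for all large $t$, then $\sigma$ is empty.
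\end{claim}
\begin{proof}
Take $\sigma_1<\sigma<\sigma_2$ close to $\sigma$. By Lemma \ref{lem:mono}, $H_\kappa(t,\sigma_it)$ has a limit $l_i$. Following the segment of speed $\sigma_1/2$ from $(t,\sigma_2t)$ to the line $x=\sigma_1t$, we get $l_1\le l_2$. On the other hand,
\[
\|u(t)\|^2_{H^1(\sigma_1t<x<\sigma_2t)}\lesssim H_\kappa(t,\sigma_1t)-H_\kappa(t,\sigma_2t)+o(1).\qedhere
\]
\end{proof}

Let $S\subset\R^2$ be the set of values of the cuts of $u$. It is nonempty and, by a diagonal argument, compact. The function
\[
\underline H(\kappa)=\min_{(P,E)\in S}(E+\kappa P)
\]
is concave. Call $\sigma$ \textit{regular} if $\underline H$ is differentiable at $\kappa(\sigma)$. All but countably many speeds are regular. For regular $\sigma$ the minimizer $(P_\sigma,E_\sigma)$ is unique, because $P_\sigma=\underline H'(\kappa(\sigma))$.

\begin{claim}\label{cl:reg}
Every regular $\sigma$ is empty, and $(P,E)(t,\sigma t)\to(P_\sigma,E_\sigma)$.
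\end{claim}
\begin{proof}
Take a cut $(t_n,y_n)$ with value $(P_\sigma,E_\sigma)$. Proposition \ref{prop:bar} applies to $u(t_n+\cdot,y_n+\cdot)$ with $T_n=\infty$. Its first conclusion for one large $n$, together with Claim \ref{cl:wedge}, shows that $\sigma$ is empty. So shifting the line $x=\sigma t$ by a constant changes $H_{\kappa(\sigma)}$ by $o(1)$ as $t\to\infty$. The second conclusion, with $n\to\infty$, now gives
\[
\limsup_{t\to\infty}H_{\kappa(\sigma)}(t,\sigma t)\le\underline H(\kappa(\sigma)).
\]
Every limit point of $(P,E)(t,\sigma t)$ belongs to $S$, so it is the minimizer.
\end{proof}

Suppose that $c$ is not empty, and that $\sigma_1<c<\sigma_2$ are regular. By Claim \ref{cl:wedge} with $\kappa=1$, every wedge around $x=ct$ contains points with $|u|>\delta$ at arbitrarily large times. By the $H^1$ bound and Claim \ref{cl:reg}, $P_{\sigma_1}-P_{\sigma_2}$ is at least a positive constant which does not depend on $c,\sigma_1,\sigma_2$. Hence only finitely many speeds larger than $8a^2$ are not empty.

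Fix such a speed $c$ and put $\kappa=\kappa(c)$. All other speeds near $c$ are empty. So $(P,E)(t,\sigma t)$ has one limit $(P_-,E_-)$ for all $\sigma<c$ near $c$, and one limit $(P_+,E_+)$ for all $\sigma>c$ near $c$. Since $\underline H$ is continuous, Claim \ref{cl:reg} gives
\begin{equation}\label{cluster}
E_-+\kappa P_-=E_++\kappa P_+=\underline H(\kappa).
\end{equation}

\begin{claim}\label{cl:all}
Every cut of $u$ with $y_n/t_n\to c$ has a value with $E+\kappa P=\underline H(\kappa)$.
\end{claim}
\begin{proof}
Let $S_c$ be the set of values of these cuts. By diagonal arguments, it is compact and contains $(P_\pm,E_\pm)$. The function $\overline H(\kappa')=\max_{S_c}(E+\kappa'P)$ is convex. Take $\sigma>c$ close to $c$, such that $\overline H$ is differentiable at $\kappa(\sigma)$. Let $(t_n,y_n)$ be a cut with $y_n/t_n\to c$ whose value is the unique maximizer.

We apply Proposition \ref{prop:bar} to the reflected solutions $u_n(t,x)=u(t_n-t,y_n-x)$, with $T_n=t_n/2$. Since $\psi(-x)=1-\psi(x)$, reflection replaces a value $(P,E)$ by $(\bP(u)-P,\bE(u)-E)$. So it turns maximizers into minimizers. The cuts which appear in (M) correspond to cuts of $u$ along which $y/t$ accumulates in $[2c-\sigma,c]$. Their values lie in $S_c$, since they equal $(P_-,E_-)$ when the limit of $y/t$ is less than $c$. Thus (M) holds, and we get
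\[
\overline H(\kappa(\sigma))\le\lim_{n\to\infty}H_{\kappa(\sigma)}\big(\tfrac{t_n}2,\,y_n-\tfrac{\sigma t_n}2\big)=E_-+\kappa(\sigma)P_- .
\]
Letting $\sigma\to c$ and using \eqref{cluster}, we obtain $\overline H(\kappa)\le\underline H(\kappa)$.
\end{proof}

\begin{claim}\label{cl:prof}
Let $t_n\to\infty$ and $x_n/t_n\to c$. Then every nonzero profile $U$ of $u(t_n+\cdot,x_n+\cdot)$ is a soliton of speed $c$.
\end{claim}
\begin{proof}
Let $H^U_\kappa$ be the function $H_\kappa$ computed for $U$. We first check that
\begin{equation}\label{zero}
U(s_l,y_l+\cdot)\to0\text{ locally uniformly}\quad\Longrightarrow\quad H^U_\kappa(s_l,y_l)\to0 .
\end{equation}
By continuity in time, we may assume that \eqref{strong} holds at each $s_l$. Choose $r_l$ large, and then $n=n(l)$ large. Then
\[
H^U_\kappa(s_l,y_l)=H_\kappa(t_n+s_l,x_n+y_l)-H_\kappa(t_n+s_l,x_n+r_l)+o(1).
\]
Up to subsequences, both sequences of points are cuts to which Claim \ref{cl:all} applies. This proves \eqref{zero}.

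Taking $s_l=0$ and $y_l\to-\infty$ gives $\mathbb H_\kappa(U)=0$. Also, \eqref{zero} and the $H^1$ bound imply that, for each $\epsilon>0$, the measure of $\{y:|H^U_\kappa(s,y)|>\epsilon\}$ is bounded uniformly in $s$. Averaging over $y$ with the weight $T^{-1}\phi'(y/T\mp\sigma)$, we see that for every step $\phi$ and every $\sigma$
\[
\int\phi(x/T\mp\sigma)\,h_\kappa[U](\pm T,x)\,dx\to0 .
\]
Now take $\sigma\in(0,c)$. Then $h_{\kappa(\sigma)}=h_\kappa-(\kappa-\kappa(\sigma))p$ with $\kappa>\kappa(\sigma)$. So \eqref{fw} and \eqref{bw} become
\begin{align*}
\liminf_{T\to\infty}\int\phi(x/T-\sigma)\,p[U](T,x)\,dx&\ge\phi(0)\bP(U),\\
\limsup_{T\to\infty}\int\phi(x/T+\sigma)\,p[U](-T,x)\,dx&\le\phi(0)\bP(U).
\end{align*}
In the first inequality choose $\phi(-\sigma/2)=0$ and $\phi(0)=1$. In the second choose $\phi(0)=0$ and $\phi(\sigma/2)=1$. We obtain \eqref{nd} with $\beta=\sigma/2$. By Theorem \ref{thm:A}, $U$ is a soliton. Since $\mathbb H_{\kappa(c)}(U)=0$, Lemma \ref{lem:sol} shows that its speed is $c$.
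\end{proof}

Let $u^c(t,x)=\chi(x/t)u(t,x)$, where $\chi$ is a smooth cutoff equal to $1$ near $c$ and with small support. By \eqref{cluster},
\[
\bP(u^c(t))\to P_--P_+,\qquad \mathbb H_\kappa(u^c(t))\to0 .
\]
Given $t_n\to\infty$, we extract one after the other the nonzero weak limits of translates of $u^c(t_n)$. By Claim \ref{cl:prof} each of them is a translate of $Q_c$. Each carries the mass $\bP(Q_c)$, so the extraction stops. Along a subsequence,
\[
u^c(t_n)=\sum_{i=1}^NQ_c(\cdot-x^i_n)+\varrho_n,\qquad |x_n^i-x_n^{l}|\to\infty\ \ (i\ne l),
\]
where $\|\varrho_n\|_{L^\infty}\to0$ and $\varrho_n(\cdot+x_n^i)\rightharpoonup0$ in $H^1$. Mass and energy decouple in this sum, and $\mathbb H_\kappa(Q_c)=0$. Hence
\[
\tfrac12\|\partial_x\varrho_n\|_{L^2}^2+\tfrac\kappa2\|\varrho_n\|_{L^2}^2=\mathbb H_\kappa(u^c(t_n))+o(1)\to0 .
\]
In particular $N=(P_--P_+)/\bP(Q_c)$ does not depend on the sequence.

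Since $t_n$ was arbitrary, the $H^1$ distance from $u^c(t)$ to the sums of $N$ translates of $Q_c$ tends to $0$ as $t\to+\infty$. The centers are $ct+o(t)$ and their mutual distances diverge. We do this for each speed which is not empty. The rest of the region $x>\beta t$ is covered by \eqref{far} and by finitely many wedges around empty speeds. This completes the proof of Theorem \ref{thm:B}. \qed

\end{document}
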